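\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mk}{\mathfrak}
\newcommand{\ms}{\mathscr}
\newcommand{\eps}{\varepsilon}
\newcommand{\hS}{\widehat\Sigma}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\title[Free boundary minimal surfaces in convex three-balls]{Existence of free boundary minimal surfaces of every topological type in convex three-balls}
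\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact three-manifold with nonnegative Ricci curvature and strictly convex boundary contains an embedded free boundary minimal surface of genus $\mk g$ with $b$ boundary components, for every $\mk g\geq0$ and $b\geq1$. This settles the existence part of a conjecture of Ko and Shao, and it is new for convex bodies in $\mb R^3$. The proof combines a min-max theory relative to surfaces of smaller topology, modelled on that of X. Li and Z. Wang \cite{LW}, with a Borsuk--Ulam argument for a reflection group that need not preserve the metric. It uses the regularity and multiplicity one theory of Sarnataro--Stryker--Wang--Zhou \cite{SSWZ}.
\end{abstract}

\maketitle

\section{Introduction}

In their work on compactness \cite{FL}, A. Fraser and M. Li asked which compact orientable surfaces with boundary can be embedded as free boundary minimal surfaces in the Euclidean three-ball. After many partial results, among them those of Fraser--Schoen \cite{FS} and Carlotto--Franz--Schulz \cite{CFS}, Karpukhin--Kusner--McGrath--Stern \cite{KKMS} showed that all of them can. These constructions depend on the symmetries of the ball or on its relation to the Steklov problem.

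Much less is known for a general convex body, or for a three-manifold with nonnegative Ricci curvature and strictly convex boundary. Gr\"uter--Jost \cite{GJ} found an embedded disk in every convex body. Haslhofer--Ketover \cite{HK} obtained a second disk and Sarnataro--Stryker--Wang--Zhou \cite{SSWZ} a third. An annulus was found by Maximo--Nunes--Smith \cite{MNS}; see also Ach\'e--Maximo--Wu \cite{AMW}. The Almgren--Pitts theory of Li--Zhou \cite{LZ} gives infinitely many surfaces, with no control of their topology. Recently, Ko--Shao \cite{KS} constructed three annuli. They conjectured that every other topological type with at least two boundary components occurs as well, with a bound on the Morse index \cite[Conjecture 1.7]{KS}. We solve the existence problem for all types.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a compact connected three-manifold with nonnegative Ricci curvature and nonempty strictly convex boundary. For all integers $\mk g\geq 0$ and $b\geq 1$, $(M,g)$ contains a connected, orientable, properly embedded free boundary minimal surface of genus $\mk g$ with $b$ boundary components.
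\end{theorem}

Strict convexity means that the second fundamental form of $\partial M$ is positive definite. To our knowledge, the disk and the annulus were the only types known to occur in every such domain of $\mb R^3$. For the round ball we obtain a new proof of the realization theorem of \cite{KKMS}. We do not address the index bound proposed in \cite{KS}.

Our starting point is the construction of minimal tori in $S^3$ by X. Li and Z. Wang \cite{LW}. They run min-max in the space of tori \emph{relative to} the space of spheres. By multiplicity one \cite{WZ} and White's local min-max theorem \cite{Wh,MN}, a minimal sphere cannot stop a relative class from descending. The problem is thereby reduced to a question about the relative space which does not involve the metric.

We make the same reduction for surfaces with boundary. Fix a surface $\Sigma\subset M$ of the desired type, with negative Euler characteristic. We consider the surfaces $f(\Sigma)$, where $f:M\to M$ is an \emph{admissible} map, that is, a composition of diffeomorphisms and of maps collapsing a ball or a half-ball to a point. The role of the spheres is played by the \emph{pinched} maps, which collapse a topologically essential part of $\Sigma$. Section \ref{sec:prelim} contains the precise definitions.

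\begin{theorem}[Relative Min-max Theorem]\label{thm:minmax}
Let $g$ be a generic metric on the three-ball with positive Ricci curvature and strictly convex boundary. If no embedded free boundary minimal surface is diffeomorphic to $\Sigma$, then every admissible family deforms to a family of pinched maps.
\end{theorem}

\begin{theorem}\label{thm:topology}
If $2\mk g+b\geq3$ and $b\geq 1$, there are a surface $\Sigma$ of genus $\mk g$ with $b$ boundary components and an admissible family which does not deform to a family of pinched maps.
\end{theorem}

Theorem \ref{thm:minmax} also owes much to Chu--Li \cite{CL} and Chu--Li--Wang \cite{CLW}. We take from them the use of surfaces with finitely many singular points and the removal of short loops by shrinking small balls. The analogue of Theorem \ref{thm:minmax} for closed surfaces is the main theorem of \cite{CLW}, and Ko--Shao \cite{KS} adapted the scheme of \cite{CL} to annuli. The closest precedent for Theorem \ref{thm:topology} is due to Chu \cite{Chu}, who found minimal surfaces of every genus in three-spheres of positive Ricci curvature. He follows the homology of the two complementary regions through a deformation. Our argument is different, and it controls the genus and the number of boundary components together.

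\subsection{Sketch of the proof}
For Theorem \ref{thm:minmax}, we minimize the largest area among the members of a family that are not pinched. If this width is positive, it is the area of a minimal surface $\Gamma$, and all members of nearly maximal area can be brought close to $\Gamma$. If $\Gamma$ is not diffeomorphic to $\Sigma$, each of them contains a short essential loop, which we collapse. Partially collapsed members have gained some area. We pay for it by pushing them along the unstable directions of $\Gamma$. The width drops, which is a contradiction.

In \cite{LW}, the relative space is studied in the round metric, where minimal tori are classified. No classification is available here, and we keep only the symmetries of the round model. We choose $\Sigma$ invariant under a group $G=\mb Z_2\times\mb Z_2$ of reflections, with a polygon as fundamental domain. Collapsing sides of the polygon gives a family of equivariant maps, parametrized by a ball and pinched along its boundary.

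A deformation produced by min-max has no reason to be equivariant. However, a pinched map stays pinched under all later deformations, so deformations can be patched together in the parameter space. If every family could be pinched, we could therefore pinch our family in a way that depends equivariantly on a point of a product of spheres. By a Borsuk--Ulam argument, in the spirit of the Smith--Borel localization theorem \cite{Bo}, the collapsed curves may then be treated as if they were $G$-invariant. Invariant systems of curves are systems of disjoint diagonals of the polygon, and a degree computation gives a contradiction.

\subsection{Outline of the paper}
Section \ref{sec:prelim} introduces admissible families, states the results that we quote, and proves a deformation theorem. Theorem \ref{thm:minmax} is proved in Section \ref{sec:minmax}. Theorems \ref{thm:topology} and \ref{thm:main} are proved in Section \ref{sec:topology}.

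\section{Preliminaries}\label{sec:prelim}

A manifold as in Theorem \ref{thm:main} is diffeomorphic to a ball \cite{FL}, so from now on $M$ is the closed unit ball of $\mb R^3$. Fix a connected properly embedded surface $\Sigma\subset M$ of genus $\mk g$ with $b\geq1$ boundary components, where
\[
n:=2\mk g+b\geq3,
\]
and fix a component $\Omega_\Sigma$ of $M\setminus\Sigma$. Let $\hS$ be the double of $\Sigma$ along its boundary. It is a closed surface of genus $n-1\geq2$. Let $\pi:\hS\to\Sigma$ be the folding map. A loop in $\hS$ is \emph{essential} if it is not contractible.

A \emph{minimal surface} will always be compact and properly embedded, with free boundary. Denote by $\mc S(g)$ the set of minimal surfaces in $(M,g)$ whose first Betti number is at most that of $\Sigma$. We call $g$ \emph{generic} if it has positive Ricci curvature and strictly convex boundary, all its minimal surfaces are nondegenerate, and
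\begin{equation}\label{eq:generic}
\mc H^2(\Gamma)/\mc H^2(\Gamma')\notin\mb Z\quad\text{for distinct }\Gamma,\Gamma'\in\mc S(g).
\end{equation}

\begin{proposition}\label{prop:facts}
Consider metrics on $M$ with nonnegative Ricci curvature and strictly convex boundary.
\begin{enumerate}
\item Every minimal surface is connected, has nonempty boundary, separates $M$, and is unstable.
\item If $g_j\to g$ smoothly, then any sequence of $g_j$-minimal surfaces of a fixed topological type subconverges smoothly to a $g$-minimal surface of that type.
\item Every such metric is a smooth limit of generic metrics. If $g$ is generic, then $\mc S(g)$ is finite.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (1) and (2) are due to Fraser--Li \cite{FL}; for varying metrics see also \cite{MNS}. By \cite{AMW} we can approximate by metrics of positive Ricci curvature, and by \cite[Theorem 9]{ACS} the metrics without degenerate minimal surfaces are dense. Near such a metric, (2) and the implicit function theorem show that $\mc S$ consists of a fixed finite number of surfaces, which vary continuously. So \eqref{eq:generic} is an open condition there. It is achieved by small conformal changes, each supported near a point that lies on only one surface of $\mc S$ and having zero normal derivative along that surface. A second application of \cite{ACS} gives (3).
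\end{proof}

\subsection{Admissible families}
Fix a smooth function $\zeta$ on $[0,\infty)$ with $\zeta=0$ on $[0,1]$, $\zeta'>0$ on $(1,\infty)$, and $\zeta(r)=r$ for $r\geq2$. A \emph{cell} is a diffeomorphism $\psi$ from $\{|y|<3\}\subset\mb R^3$, or from $\{|y|<3,\ y_1\geq0\}$, onto a relatively open subset of $M$. Its \emph{core} and its \emph{support} are the images of $\{|y|\leq1\}$ and $\{|y|\leq2\}$. For $s\in[0,1]$, let $c^\psi_s:M\to M$ be the identity outside the support and be given in the chart $\psi$ by
\[
y\mapsto(1-s)y+s\,\zeta(|y|)\,y/|y|.
\]
This smooth map is a diffeomorphism for $s<1$. For $s=1$ it collapses the core to a point.

\begin{definition}
Let $X$ be a compact subset of some $\mb R^m$. A family $f=(f_x)_{x\in X}$ of maps $M\to M$ is \emph{admissible} if it is a composition of finitely many factors, each of which is either a $C^\infty$-continuous family of diffeomorphisms or a family $c^\psi_{s(x)}$ with $s:X\to[0,1]$ continuous. Its members are \emph{admissible maps}.

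A \emph{deformation} is an admissible family $(d_{x,s})$ over $X\times[0,1]$ all of whose factors are the identity at $s=0$. We say that $f$ \emph{deforms to} the family $(d_{x,1}\circ f_x)$. If all the factors of $d$ are diffeomorphisms, the two families are \emph{isotopic}.
\end{definition}

Both relations are transitive. For an admissible map $f$, let $K(f)$ be the set where $df$ is singular, and put $P(f)=f(K(f))$. We shall use the following properties.
\begin{enumerate}
\item[(A1)] The number of points of $P(f)$ is at most the number of factors of the second kind. The map $f$ restricts to a diffeomorphism $M\setminus K(f)\to M\setminus P(f)$, and $f(\partial M)=\partial M$.
\item[(A2)] $K(f)\subset K(d\circ f)$, with equality if $d$ is a diffeomorphism. In an admissible family, the set $\{(x,p):p\in K(f_x)\}$ is closed.
\item[(A3)] $f$ is a smooth limit of diffeomorphisms $f_j$. Given a compact set $C\subset M\setminus P(f)$, we can arrange that $f_j=f$ on $f^{-1}(C)$.
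\end{enumerate}
The first follows by induction on the number of factors, and the second from the chain rule and continuity. For the third, replace every factor $c^\psi_1$ by $c^\psi_s$ and let $s\to1$. The resulting maps $f_j\circ f^{-1}$ tend to the identity near $C$. By isotopy extension they agree on $C$ with diffeomorphisms $e_j\to\mathrm{id}$ of $M$, and we replace $f_j$ by $e_j^{-1}\circ f_j$.

\begin{definition}
Put $F(f)=\pi^{-1}(K(f)\cap\Sigma)$. The map $f$ is \emph{pinched} if $F(f)$ is not contained in any embedded open disk of $\hS$.
\end{definition}

In particular, $f$ is pinched if $F(f)$ contains an essential loop. By (A2), if $f$ is pinched then so is $d\circ f$ for every admissible $d$.

For $X\subset\mb R^m$, put $\kappa=3^m$. By a \emph{grid cover} of $X$ we mean the finite open cover $\{O_\alpha\}$ by the slightly enlarged cubes of a fine grid, together with cutoff functions $\beta_\alpha:X\to[0,1]$ supported in $O_\alpha$ such that the sets $\{\beta_\alpha=1\}$ cover $X$. Each $O_\alpha$ meets at most $\kappa-1$ others. The cover splits into $\kappa$ classes, each consisting of pairwise disjoint sets.

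\subsection{Notations in min-max theory}
We follow \cite{WZ,SSWZ}. An admissible map $f$ determines a varifold and a set,
\[
[f]=\big(f_\#|\Sigma|,\ f(\Omega_\Sigma)\big),
\]
and we write $\Area(f)$ for the mass of $f_\#|\Sigma|$. Let $\ms E$ be the set of all $[f]$ with $f$ a diffeomorphism. A \emph{pair} is an element of the closure of $\ms E$ for the metric
\[
\ms F\big((V,\Omega),(V',\Omega')\big)=\mathbf F(V,V')+\vol(\Omega\triangle\Omega'),
\]
where $\mathbf F$ is the varifold metric of \cite{Pi}. The pairs of mass at most a given constant form a compact set. Every pair satisfies $\Per(\Omega)\leq\|V\|(M)$, where $\Per$ is the perimeter in the interior of $M$. The map $f\mapsto[f]$ is continuous for the $C^1$ topology, so each $[f]$ is a pair by (A3). For a minimal surface $\Gamma$, let $\mc G(\Gamma)$ consist of the two elements $(|\Gamma|,\Omega)$ with $\Omega$ a component of $M\setminus\Gamma$. We also put $\mc G(\emptyset)=\{(0,\emptyset),(0,M)\}$.

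Let $h\in C^\infty(M)$ vanish near $\partial M$, and set
\[
\mc A^h(V,\Omega)=\|V\|(M)-\int_\Omega h.
\]
A pair is \emph{$\mc A^h$-stationary} if the first variation of $\mc A^h$ vanishes for all vector fields tangent to $\partial M$. An \emph{$(\eps,\delta)$-deformation} of a pair $v$ in a relatively open set $U$ is an isotopy $(\varphi_s)_{s\in[0,1]}$ of $M$, supported in $U$, with $\varphi_0=\mathrm{id}$ and
\[
\mc A^h(\varphi_sv)\leq\mc A^h(v)+\delta\ \text{ for all }s,\qquad\mc A^h(\varphi_1v)\leq\mc A^h(v)-\eps.
\]
For $r\in(0,\infty]$, an \emph{$(N,r)$-collection} consists of $N$ concentric annuli $\mathrm{An}(p;s_i,r_i)$ with $r_1\leq r$ and $2r_{i+1}<s_i$.

\begin{definition}
A pair is \emph{$(h,N,r)$-critical} if it is $\mc A^h$-stationary and is the limit of a sequence $v_j\in\ms E$ with the following almost minimizing property. For some positive $\eps_j,\delta_j\to0$, every $(N,r)$-collection contains an annulus in which $v_j$ has no $(\eps_j,\delta_j)$-deformation.
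\end{definition}

This definition involves only smooth surfaces diffeomorphic to $\Sigma$. The next theorem is the regularity and multiplicity one theory that we quote.

\begin{theorem}[\cite{SSWZ}]\label{thm:SSWZ}
Let $g$ be generic and $N\in\mb N$.
\begin{enumerate}
\item If $(V,\Omega)$ is $(0,N,r)$-critical and $V\neq0$, then $V=k|\Gamma|$ for some $\Gamma\in\mc S(g)$ and $k\in\mb N$. If $k=1$, then $(V,\Omega)\in\mc G(\Gamma)$.
\item For every $\Lambda>0$ there is a function $h$ with the following property. If $\eps_j\downarrow0$ and there are $(\eps_jh,N,\infty)$-critical pairs whose masses converge to $L\in(0,\Lambda)$, then $L=\mc H^2(\Gamma)$ for some $\Gamma\in\mc S(g)$.
\end{enumerate}
\end{theorem}

In \cite[Theorems 2.2 and 3.4]{SSWZ} these conclusions are worded for the pairs produced from a smooth sweepout. The sweepout serves there only to produce a critical pair, and Theorem \ref{thm:SSWZ} records what is then proved about such pairs. Part (1) is the regularity theorem, which rests on \cite{GJ,WZ}, together with the topological bound of Franz--Schulz \cite{FrS}. Both use only small annuli. In part (2), the function $h$ is the one constructed in the proof of \cite[Theorem 3.4]{SSWZ}, and it depends only on $g$, $N$ and $\Lambda$. For this $h$, a limit of higher multiplicity is stable by \cite[Proposition 3.1]{SSWZ}. We have simplified both conclusions using Proposition \ref{prop:facts}(1).

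\subsection{Deformation theorem}
We now produce critical pairs from admissible families, by the argument of Almgren and Pitts \cite{Pi}; compare \cite{MN,WZ,CL}. For an admissible family $f$ over $X$ and a nonempty compact set $Y\subset X$, put
\[
\mathbf L^h(f,Y)=\inf_{f'\text{ isotopic to }f}\ \max_{x\in Y}\mc A^h[f'_x],\qquad\mathbf L(f,Y)=\mathbf L^0(f,Y).
\]

\begin{theorem}\label{thm:deformation}
Let $g$ be generic and suppose that $L=\mathbf L(f,Y)>0$. Then $L=\mc H^2(\Gamma)$ for some $\Gamma\in\mc S(g)$. Moreover, for every $\rho>0$ there are $\eta>0$ and a family $f'$ isotopic to $f$ such that
\[
x\in Y,\ \Area(f'_x)\geq L-\eta\quad\Longrightarrow\quad\ms F\big([f'_x],\mc G(\Gamma)\big)<\rho.
\]
\end{theorem}

\begin{proof}
Let $q$ bound the cardinality of $P(f_x)$ for $x\in X$. The same bound holds for all isotopic families. Put $N=q+2\kappa$.

\begin{claim}\label{claim:pitts}
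Fix $h$ and $r\in(0,\infty]$. Put $L^h=\mathbf L^h(f,Y)$, and let $\mc C$ be the set of $(h,N,r)$-critical pairs with $\mc A^h=L^h$. For every $\rho>0$ there are $\eta>0$ and families $f'$, $f''$ isotopic to $f$ such that, for all $x\in Y$:
\begin{enumerate}
\item[(a)] $f''_x=\varphi_x\circ f'_x$, where $\varphi_x$ is a diffeomorphism supported in $\kappa$ balls of radius at most $r$;
\item[(b)] $\mc A^h[f''_x]\leq\mc A^h[f'_x]+\rho$;
\item[(c)] if $\mc A^h[f''_x]\geq L^h-\eta$, then $[f'_x]$ is at distance less than $\rho$ from a point of $\mc C$.
\end{enumerate}
In particular, $\mc C\neq\emptyset$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:pitts}]
The tightening map (\cite[\S4]{CD}, \cite[\S2.2]{WZ}) is a continuous choice of isotopy on the space of pairs, so it applies to admissible families. It gives families $f^j$ isotopic to $f$, with $\max_Y\mc A^h[f^j_x]\to L^h$, such that every subsequential limit of pairs $[f^j_{x_j}]$ with $x_j\in Y$ and $\mc A^h[f^j_{x_j}]\to L^h$ is $\mc A^h$-stationary. Let $\mc K$ be the compact set of those limits whose distance from $\mc C$ is at least $\rho$.

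No element of $\mc K$ is critical. By compactness there is $\eps>0$ with the following property: for every $v\in\ms E$ within $2\eps$ of $\mc K$ and every $\delta>0$, there is an $(N,r)$-collection in each annulus of which $v$ has an $(\eps,\delta)$-deformation. Fix $j$, put $\delta=1/j$, and let
\[
Y_j=\{x\in Y:\ms F([f^j_x],\mc K)\leq\eps\}.
\]

Let $x\in Y_j$ and $v=(V,\Omega)=[f^j_x]$. Since $\|V\|$ has no atoms, there is $r_0>0$ such that $\|V\|(B)+\int_B|h|<\eps$ for all closed balls $B$ of radius $r_0$. By (A3), there is $v'\in\ms E$ within $2\eps$ of $\mc K$ which satisfies the same bound and agrees with $v$ outside the $r_0/4$-neighborhood of $P(f^j_x)$. Take the collection associated with $v'$. Each of its annuli has outer radius greater than $r_0$, because $\mc A^h$ can be lowered there by $\eps$. The annuli are therefore more than $r_0$ apart, and at most $q$ of them meet that neighborhood. Discard these, and keep every second one of the others. We obtain $\kappa$ concentric annuli, with $4r_{i+1}<s_i$, in each of which $v$ has an $(\eps,\delta)$-deformation. The same isotopies are $(\eps/2,2\delta)$-deformations of $[f^j_y]$ for all $y$ in a neighborhood $U_x$ of $x$.

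Take a grid cover so fine that each $O_\alpha$ meeting $Y_j$ lies in some $U_x$, and ignore the other $O_\alpha$. Each $\alpha$ then has $\kappa$ annuli. We select one annulus $A_\alpha$ for each $\alpha$ so that $A_\alpha\cap A_{\alpha'}=\emptyset$ whenever $\alpha\neq\alpha'$ and $O_\alpha\cap O_{\alpha'}\neq\emptyset$. Among the remaining annuli of the indices not yet treated, select one of least outer radius. It meets at most one remaining annulus of each untreated neighboring index, since the gaps between those annuli exceed its diameter. Delete that annulus, and repeat. An index loses at most $\kappa-1$ annuli, so every index is treated.

Let $\varphi^\alpha$ be the isotopy in $A_\alpha$, and let $\tilde f^j_x$ be $f^j_x$ followed by all the maps $\varphi^\alpha_{\beta_\alpha(x)}$. At each $x$ at most $\kappa$ of these act, and their supports are disjoint, so their effects on $\mc A^h$ add. Hence
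\[
\mc A^h[\tilde f^j_x]\leq\mc A^h[f^j_x]+\frac{2\kappa}j\quad\text{on }Y,\qquad
\mc A^h[\tilde f^j_x]\leq\mc A^h[f^j_x]+\frac{2\kappa}j-\frac\eps2\quad\text{on }Y_j.
\]
For large $j$, take $f'=f^j$, $f''=\tilde f^j$ and $\eta=1/j$. Then (a) and (b) hold. If (c) failed at points $x_j$ for infinitely many $j$, the first inequality would show that $[f^j_{x_j}]$ subconverges to a point of $\mc K$. Then $x_j\in Y_j$ along a subsequence, contradicting the second inequality. Finally, some $x\in Y$ has $\mc A^h[f''_x]\geq L^h$, so $\mc C\neq\emptyset$.
\end{proof}

Take $h$ from Theorem \ref{thm:SSWZ}(2) with $\Lambda=L+1$. Claim \ref{claim:pitts} gives $(h/j,N,\infty)$-critical pairs whose masses tend to $L$. Hence $L=\mc H^2(\Gamma)$ with $\Gamma\in\mc S(g)$. By Theorem \ref{thm:SSWZ}(1) and \eqref{eq:generic}, every $(0,N,r)$-critical pair of mass $L$ lies in $\mc G(\Gamma)$.

Now apply Claim \ref{claim:pitts} with $h=0$ and $r=\rho=1/i$, obtaining $\eta_i$, $f'_i$ and $f''_i$. Suppose that $x_i\in Y$ and $\Area(f''_{i,x_i})\geq L-\eta_i$. By (c), the pairs $[f'_{i,x_i}]$ approach $\mc G(\Gamma)$. Their mass in the $\kappa$ shrinking balls of (a) therefore tends to zero. By (b), the same holds for $[f''_{i,x_i}]$. The two pairs agree outside these balls, so $[f''_{i,x_i}]$ also approaches $\mc G(\Gamma)$. Thus $f''_i$ is the required family for large $i$.
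\end{proof}

\section{Relative min-max theory}\label{sec:minmax}

In this section $g$ is generic. Let $\Gamma$ be a minimal surface and $\Omega$ a component of $M\setminus\Gamma$. Since $\Gamma$ meets $\partial M$ orthogonally, we can fix a smooth vector field $Z$, tangent to $\partial M$, which is the outer unit normal of $\Omega$ along $\Gamma$ and satisfies $|Z|<1$ off $\Gamma$. Then
\begin{equation}\label{eq:Z}
\int_\Omega\dv Z=\mc H^2(\Gamma).
\end{equation}

\subsection{Interpolation theorem}
Let $\mc G$ be either $\mc G(\emptyset)$, or $\mc G(\Gamma)$ for a minimal surface $\Gamma$ that is not diffeomorphic to $\Sigma$.

\begin{lemma}\label{lem:short}
For every $r>0$ there is $\rho>0$ such that, if $f$ is admissible and $\ms F([f],\mc G)<\rho$, then $\diam f(\pi(\gamma))<r$ for some essential loop $\gamma$ in $\hS$.
\end{lemma}

\begin{proof}
Suppose not. By (A3) there are diffeomorphisms $f_j$ such that $[f_j]=(|S_j|,\Omega_j)$ converges to an element of $\mc G$ and
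\begin{equation}\label{eq:long}
\diam f_j(\pi(\gamma))\geq r/2\quad\text{for every essential loop }\gamma.
\end{equation}
Double the conformal structure that $f_j$ induces on $\Sigma$, and give $\hS$ the corresponding hyperbolic metric. The Dirichlet energy of $f_j\circ\pi$ is $2\mc H^2(S_j)$, which is bounded. If the systole tended to zero along a subsequence, the collar lemma would give essential annuli conformal to $S^1\times[0,T_j]$ with $T_j\to\infty$. One of their circles would have an image of length tending to zero, contrary to \eqref{eq:long}.

By Mumford's compactness theorem, the hyperbolic surfaces subconverge, and so do their reflections. After reparametrizing, we have metrics $k_j\to k$ on $\Sigma$ and conformal embeddings $u_j:(\Sigma,k_j)\to M$ with images $S_j$. We may assume that $u_j\to u$ weakly in $W^{1,2}$, strongly in $L^2$ and almost everywhere. The trace of $u$ on $\partial\Sigma$ takes values in $\partial M$.

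The map $u$ is not constant. Otherwise, by Fubini's theorem, there would be circles parallel to a component of $\partial\Sigma$ on which $u_j$ is bounded in $W^{1,2}$ and tends to a constant in $L^2$. The convergence on these circles would be uniform, contrary to \eqref{eq:long}. In particular $\mc H^2(S_j)\not\to0$, so $[f_j]\to(|\Gamma|,\Omega)\in\mc G(\Gamma)$.

Let $\nu_j$ be the outer unit normal of $\Omega_j$ along $S_j$. By \eqref{eq:Z},
\[
\int_{S_j}|\nu_j-Z|^2\leq2\mc H^2(S_j)-2\int_{\Omega_j}\dv Z\longrightarrow0.
\]
Passing to a subsequence, orient $\Sigma$ so that the complex structures $J_j$ of $k_j$ satisfy $du_j\circ J_j=\nu_j\times du_j$. Then $du_j\circ J_j-Z(u_j)\times du_j\to0$ in $L^2$, and in the limit
\[
du\circ J=Z(u)\times du.
\]
Since $|Z|<1$ off $\Gamma$, we have $du=0$ almost everywhere on $\{u\notin\Gamma\}$. The function $\dist(u,\Gamma)$ thus has zero gradient and is constant. As $u$ is not constant, this function vanishes. So $u$ is a weakly holomorphic map $\Sigma\to\Gamma$ taking $\partial\Sigma$ into $\partial\Gamma$.

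By reflection, $u$ extends to a weakly holomorphic $W^{1,2}$ map between the doubles of $\Sigma$ and $\Gamma$. Such a map is weakly harmonic, hence smooth \cite{He}, hence holomorphic. The area of $u$ is at most $\lim\mc H^2(S_j)=\mc H^2(\Gamma)$, so the extension has degree one. It is therefore a biholomorphism commuting with the reflections. This makes $\Gamma$ diffeomorphic to $\Sigma$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:pinch}
For all $m\in\mb N$ and $\theta>0$ there is $\rho>0$ with the following property. Let $f$ be admissible over $X\subset\mb R^m$, and let $C\subset X$ be a compact set on which $\ms F([f_x],\mc G)<\rho$. Then there is a deformation $d$ such that, for all $x\in C$:
\begin{enumerate}
\item $d_{x,1}\circ f_x$ is pinched;
\item $\Area(\varphi\circ d_{x,s}\circ f_x)\leq\Area(\varphi\circ f_x)+\theta\Lip(\varphi)^2$ for all $s\in[0,1]$ and all diffeomorphisms $\varphi$.
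\end{enumerate}
\end{proposition}

\begin{proof}
Rescaled interior and boundary charts give a constant $C_0\geq1$ with the following property. For every $p\in M$ and every small $r>0$, there is a cell $\psi$ whose core contains $B_r(p)$, whose support lies in $B_{C_0r}(p)$, and for which $\Lip(c^\psi_s)\leq C_0$ for all $s$. Let $r_0$ be small, put $r_i=(4C_0)^ir_0$, and take $\rho$ from Lemma \ref{lem:short} for the radius $r_0$.

Choose a fine grid cover and keep only the sets $O_\alpha$ that meet $C$. For each of them there are an essential loop $\gamma_\alpha$ and a point $p_\alpha$ such that
\[
f_x(\pi(\gamma_\alpha))\subset B_{r_0}(p_\alpha)\quad\text{for all }x\in O_\alpha.
\]
Number the classes of the cover $0,\dots,\kappa-1$. If $O_\alpha$ is in class $i$, let $\psi_\alpha$ be the cell associated with $B_{r_i}(p_\alpha)$. Let $d_{x,s}$ be the composition of the maps $c^{\psi_\alpha}_{s\beta_\alpha(x)}$, with lower classes acting first.

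At each $x$, at most one map of class $i$ acts, and it moves points by at most $2C_0r_i=r_{i+1}/2$. By induction, if $x\in O_\alpha$, the image of $\gamma_\alpha$ lies in $B_{r_i}(p_\alpha)$ after the classes below $i$ have acted. Hence $\gamma_\alpha\subset F(d_{x,1}\circ f_x)$ whenever $\beta_\alpha(x)=1$. This proves (1).

The map $d_{x,s}$ is $C_0^\kappa$-Lipschitz, and it is the identity outside $\kappa$ balls of radius $r_\kappa$. If $\rho$ is small enough in terms of $r_0$, the mass of $[f_x]$ in any such ball is at most $C_1r_\kappa^2$ for $x\in C$, where $C_1$ depends only on $\mc G$. So (2) holds once $r_0$ is so small that $\kappa C_0^{2\kappa}C_1r_\kappa^2\leq\theta$.
\end{proof}

\subsection{Local min-max theorem}
The following is the free boundary form of a theorem of White \cite{Wh} and Marques--Neves \cite[Theorem 6.1]{MN}; see also \cite{JZZ}. We include the proof, which follows theirs.

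\begin{proposition}\label{prop:local}
Let $\Gamma$ be a minimal surface of index $k$ and area $L$. There are $\mu,\rho_0>0$ and a smooth family of diffeomorphisms $\varphi_v$, $v\in\overline B{}^k$, with $\varphi_0=\mathrm{id}$, such that for every pair $(V,\Omega')$ within $\rho_0$ of $\mc G(\Gamma)$, the function $A_V(v)=\|(\varphi_v)_\#V\|(M)$ is concave and satisfies
\[
\max_{\partial B^k}A_V\leq L-2\mu,\qquad\max_{\overline B{}^k}A_V\geq L.
\]
\end{proposition}

\begin{proof}
Let $Q$ be the index form of $\Gamma$. Let $\phi_1,\dots,\phi_k$ be $L^2$-orthonormal eigenfunctions with negative eigenvalues, extended smoothly to $M$. For $E\subset M$ put
\[
\Psi(E)=\Big(\int_E\phi_i-\int_\Omega\phi_i\Big)_{i=1}^k.
\]
We first show that
\begin{equation}\label{eq:white}
\Per(E)\geq L\quad\text{if }\Psi(E)=0\text{ and }\vol(E\triangle\Omega)\text{ is small}.
\end{equation}
Suppose that sets $E_j$ violate this, with $\eps_j=\vol(E_j\triangle\Omega)\to0$. Since $\Gamma$ is nondegenerate, we can choose $\Lambda>2\sup|\dv Z|$ so that $\frac12Q(w)+\Lambda\sum_i(\int_\Gamma w\phi_i)^2$ is coercive on $W^{1,2}(\Gamma)$. Let $E_j'$ minimize
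\[
\Per(E)+\Lambda|\Psi(E)|^2+\Lambda\big(\vol(E\triangle\Omega)-\eps_j\big)_+.
\]
The minimum is less than $L$. By \eqref{eq:Z}, $\Per(E)\geq L-\sup|\dv Z|\vol(E\triangle\Omega)$. Hence $\vol(E_j'\triangle\Omega)\leq2\eps_j$ and $\Per(E_j')\to L$.

The sets $E_j'$ minimize the perimeter up to a fixed multiple of the volume change. Their boundaries are therefore free boundary varifolds with uniformly bounded mean curvature, and they converge to $|\Gamma|$. By the regularity theorems of Allard and Gr\"uter--Jost \cite{Al,GJ2}, they are graphs over $\Gamma$, along the flow of $Z$, of functions $w_j\to0$ in $C^1$. Taylor expansion gives
\[
\Per(E_j')+\Lambda|\Psi(E_j')|^2=L+\tfrac12Q(w_j)+\Lambda\sum_i\Big(\int_\Gamma w_j\phi_i\Big)^2+o\big(\|w_j\|^2_{W^{1,2}}\big)\geq L
\]
for large $j$. This contradiction proves \eqref{eq:white}.

Let $\varphi_v$ be the time-$a$ flow of $\sum v_i\phi_iZ$, where $a>0$ is small. Then $A_{|\Gamma|}$ has a critical point at $0$ and negative definite Hessian on $\overline B{}^k$. Moreover $\Psi(\varphi_v\Omega)=av+O(a^2)$. For a suitable $\mu>0$ and all pairs $(V,\Omega')$ near $(|\Gamma|,\Omega)$, it follows that $A_V$ is concave, and that $A_V(v)\leq L-2\mu$ and $\Psi(\varphi_v\Omega')\cdot v>0$ for $|v|=1$. By Brouwer's theorem, $\Psi(\varphi_v\Omega')=0$ for some $v$. Then \eqref{eq:white} gives $A_V(v)\geq\Per(\varphi_v\Omega')\geq L$. Near the other element of $\mc G(\Gamma)$, apply the same argument to $M\setminus\Omega'$.
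\end{proof}

\subsection{Relative min-max theorem}

\begin{proof}[Proof of Theorem \ref{thm:minmax}]
For an admissible family $f$ over $X\subset\mb R^m$, let $Y(f)$ be the closure of the set of $x$ for which $f_x$ is not pinched. Isotopies do not change $Y(f)$, and deformations can only shrink it. Suppose that $Y$ is nonempty for every family to which the given one deforms. By Theorem \ref{thm:deformation}, the numbers $\mathbf L(f,Y(f))$ of these families lie in the finite set $\{0\}\cup\{\mc H^2(\Gamma):\Gamma\in\mc S(g)\}$. Choose $f$ among them so that $L=\mathbf L(f,Y(f))$ is least, and put $Y=Y(f)$.

\medskip
\noindent\textbf{Case I:} \emph{$L=0$.}
After an isotopy, all members over $Y$ have arbitrarily small area. By the relative isoperimetric inequality, they are close to $\mc G(\emptyset)$. Proposition \ref{prop:pinch} with $C=Y$ deforms $f$ to a family of pinched maps, a contradiction.

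\medskip
\noindent\textbf{Case II:} \emph{$L>0$.}
Let $\Gamma$ be given by Theorem \ref{thm:deformation}. By hypothesis, it is not diffeomorphic to $\Sigma$. Take $\mu$, $\rho_0$ and $\varphi_v$ from Proposition \ref{prop:local}. Choose $\theta>0$ with $\theta\Lip(\varphi_v)^2\leq\mu$ for all $v$, and take $\rho\leq\rho_0$ from Proposition \ref{prop:pinch}. Write $a(x)=\Area(f_x)$. After an isotopy, there is $\eta>0$ such that $[f_x]$ is within $\rho$ of $\mc G(\Gamma)$ on
\[
C=\{x\in Y:a(x)\geq L-5\eta\}.
\]
Let $d$ be the deformation of Proposition \ref{prop:pinch} for this set.

Suppose that $x\in C$ and $a(x)<L$, and let $V$ be the varifold of $[f_x]$. The concave function $A_V$ does not attain its maximum at $0$. So
\[
\omega(x)=-\nabla A_V(0)/|\nabla A_V(0)|
\]
is defined and continuous in $x$, and $A_V$ decreases along the segment from $0$ to $\omega(x)$.

Choose continuous functions $\chi_1,\chi_2:\mb R\to[0,1]$ as follows. The function $\chi_1$ equals $1$ on $[L-4\eta,L-3\eta]$ and vanishes outside $(L-5\eta,L-2\eta)$. The function $\chi_2$ vanishes on $(-\infty,L-4\eta]$ and equals $1$ on $[L-3\eta,\infty)$. On $Y$, put
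\[
v(x)=\chi_1(a(x))\,\omega(x),\qquad s(x)=\chi_2(a(x)),
\]
with $v(x)=0$ where $\chi_1(a(x))=0$. Extend these to continuous maps $X\to\overline B{}^k$ and $X\to[0,1]$. Then $f$ deforms to
\[
f'_x=\varphi_{v(x)}\circ d_{x,s(x)}\circ f_x.
\]
For $x\in Y$ there are three possibilities.
\begin{itemize}
\item If $a(x)\geq L-3\eta$, then $s(x)=1$ and $f'_x$ is pinched.
\item If $L-4\eta\leq a(x)\leq L-3\eta$, then $|v(x)|=1$ and $\Area(f'_x)\leq(L-2\mu)+\mu$.
\item If $a(x)\leq L-4\eta$, then $s(x)=0$ and $\Area(f'_x)\leq a(x)$.
\end{itemize}
Hence $\Area(f'_x)\leq L-\min\{\mu,4\eta\}$ on $Y(f')$. This contradicts the minimality of $L$.
\end{proof}

\section{Topology of the relative space}\label{sec:topology}

The metric $g$ plays no role in this section until the final proof. Let $G=\mb Z_2\times\mb Z_2$ be generated by the reflections of $M$ in the planes $\{y_2=0\}$ and $\{y_3=0\}$.

\subsection{An $n$-parameter family of surfaces}
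Let $D=M\cap\{y_3=0\}$ and $p_\pm=(\pm1,0,0)$. The \emph{diameter} is the segment from $p_-$ to $p_+$. Identify a neighborhood of $D$ in $M$ equivariantly with $D\times(-2,2)$.

Choose small disjoint closed round disks in the plane of $D$, placed symmetrically about the diameter. Of these, $\mk g$ lie in the interior of $D$ and are centered on the diameter, and $b$ are centered on $\partial D$. None contains $p_-$. If $b$ is odd, one is centered at $p_+$, and if $b$ is even, none contains $p_+$. We call their intersections with $D$ the \emph{holes}. Let $w:D\to(-1,1)$ be a smooth symmetric function which is positive outside the holes, negative inside them, and vanishes to first order along the circles bounding the disks. Put
\[
\Sigma=\{(y,z)\in D\times(-2,2):z^2=w(y)\}.
\]
This is a $G$-invariant surface of genus $\mk g$ with $b$ boundary components.

The quarter $\Pi=\Sigma\cap\{y_2\geq0,\ z\geq0\}$ is a polygon with $n+2\geq5$ sides, which we identify with its projection to $D$. Label the sides $J_0,\dots,J_{n+1}$ in cyclic order, so that $J_0$ starts at $p_-$ along the diameter and $J_{n+1}\subset\partial D$ ends at $p_-$. Put $\ell=2\mk g$ if $b$ is even and $\ell=2\mk g+1$ if $b$ is odd. In the first case, $J_\ell$ and $J_{\ell+1}$ meet at $p_+$. In the second, $J_\ell$ borders the hole at $p_+$. Let $C_i\subset D$ be the union of $J_i$ and its mirror image, together with the holes that they border if $w=0$ on $J_i$.

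Call a nonempty set $\sigma\subset\{0,\dots,n+1\}$ \emph{allowed} if it omits at least one index from each of $\{0,\dots,\ell\}$ and $\{\ell+1,\dots,n+1\}$. For such a set, $\bigcup_{i\in\sigma}C_i$ does not join $p_-$ to $p_+$. Each of its components is thus contractible, and meets $\partial D$ in a point, in an arc, or not at all. A small symmetric regular neighborhood of it in $D$ is a disjoint union of disks and half-disks. Multiply these by an interval $[-z_\sigma,z_\sigma]$, with $1<z_\sigma<2$, and round the corners. We obtain the cores of finitely many cells with disjoint supports, whose simultaneous collapse $c^\sigma_s$ commutes with $G$. The union $K_\sigma$ of these cores meets $\Pi$ in a regular neighborhood of $\bigcup_{i\in\sigma}J_i$. Making the choices in order of decreasing $|\sigma|$, we arrange that $c_s^\sigma$ is supported in $K_\tau$ whenever $\sigma\subsetneq\tau$.

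The parameter space is the product of simplices
\[
X=\Big\{t\in[0,1]^{n+2}:\sum_{i=0}^\ell t_i=\sum_{i=\ell+1}^{n+1}t_i=1\Big\},
\]
which is an $n$-dimensional ball. Put $\delta=1/(4n)$ and, for allowed $\sigma$,
\[
a_\sigma(t)=\Big(\min\{\delta,\min_{i\notin\sigma}t_i\}-\max_{i\in\sigma}t_i\Big)_+,\qquad s_\sigma(t)=\min\{1,\,na_\sigma(t)/\delta\}.
\]
Let $f_t$ be the composition of the maps $c^\sigma_{s_\sigma(t)}$, with smaller sets $\sigma$ acting first. This is an admissible family of maps which commute with $G$ and fix $p_\pm$.

The sets $\sigma$ with $a_\sigma(t)>0$ are the nonempty sets of the form $\{i:t_i\leq c\}$ with $c<\delta$. They form a chain with at most $n$ members. If $t\in\partial X$, then some $t_i$ vanishes, so $\sum_\sigma a_\sigma(t)=\delta$ and some $s_\sigma(t)$ equals $1$. Let $\sigma(t)$ be the largest set with this property. By the nesting of the supports,
\begin{equation}\label{eq:boundary}
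K(f_t)=K_{\sigma(t)},\qquad\emptyset\neq\sigma(t)\subset\{i:t_i<\delta\}\qquad\text{for }t\in\partial X.
\end{equation}

\subsection{The multicurve of a pinched map}
Let $\widehat G\cong\mb Z_2^3$ be generated by $G$ and the reflection of $\hS$ across $\partial\Sigma$. It acts on $\hS$ with quotient $\Pi$. Realize $\Pi$ as a right-angled hyperbolic polygon. This gives $\hS$ a $\widehat G$-invariant hyperbolic metric. A \emph{multicurve} is a possibly empty set of pairwise disjoint simple closed geodesics in $\hS$. A \emph{weighted multicurve} is a multicurve with positive weights on its elements.

For an admissible map $f$, let $\lambda(f)$ be the set of simple closed geodesics that are freely homotopic both into $\hS\setminus F(f)$ and into every neighborhood of $F(f)$. This set is invariant under the reflection across $\partial\Sigma$.

\begin{lemma}\label{lem:multicurve}
Let $f$ be pinched.
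\begin{enumerate}
\item If $\lambda(f)=\emptyset$, there is a unique point $c(f)$ that lies on $f(\pi(\gamma))$ for every essential loop $\gamma$. It belongs to the unit sphere $\partial M$. If $\lambda(f)\neq\emptyset$, we put $c(f)=0\in\mb R^3$.
\item If $f'$ is pinched and sufficiently $C^1$-close to $f$, then $\lambda(f)\cup\lambda(f')$ is a multicurve and $c(f)\cdot c(f')\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $F(f)=\bigcap_jN_j$, where the $N_j$ are compact subsurfaces and $N_{j+1}\subset\operatorname{int}N_j$. Their boundary curves are pairwise disjoint, so they represent finitely many isotopy classes. An essential class occurring for infinitely many $j$ would belong to $\lambda(f)$. Hence, for large $j$, all components of $\partial N_j$ bound disks, and any two of these disks are nested or disjoint.

The complement $R_j$ of these disks is connected, contains an essential loop, and meets every essential loop. It is either contained in $N_j$ or disjoint from it. In the second case $F(f)$ would lie in a disk, so $R_j\subset N_j$. Since $P(f)$ is finite, the connected sets $f(\pi(R_j))$ shrink to a point $c(f)$ along a subsequence. This point lies on the image of every essential loop. Also, there are essential loops whose images lie arbitrarily close to $c(f)$, which gives uniqueness. The components of $\partial\Sigma$ are essential, so $c(f)\in\partial M$.

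(2) Represent $\gamma\in\lambda(f)$ by a loop disjoint from $F(f)$. For $f'$ near $f$, this loop misses a neighborhood of $F(f')$, and every $\gamma'\in\lambda(f')$ is homotopic into that neighborhood. So $\gamma$ and $\gamma'$ are equal or disjoint. Taking $f'=f$ shows that $\lambda(f)$ is a multicurve, hence finite, and the first assertion follows. If $c(f)$ and $c(f')$ are both nonzero, fix an essential loop whose image under $f\circ\pi$ is close to $c(f)$. Its image under $f'\circ\pi$ contains $c(f')$, so the two points are close.
\end{proof}

Two nonadjacent sides $J_i$, $J_j$ of $\Pi$, with $i<j$, are joined in $\Pi$ by a unique common perpendicular $P_{ij}$. It may itself be a side. For a simple closed geodesic $\gamma$ and $1\leq k\leq n$, put $\Theta_k(\gamma)=1$ if the image of $\gamma$ in $\Pi=\hS/\widehat G$ is some $P_{ij}$ with $i<k<j$, and put $\Theta_k(\gamma)=0$ otherwise. Extend $\Theta=(\Theta_1,\dots,\Theta_n)$ linearly to weighted multicurves. It is $G$-invariant.

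\begin{lemma}\label{lem:theta}
If $\lambda$ is a nonzero $\widehat G$-invariant weighted multicurve, then $\Theta(\lambda)$ has both a positive entry and a zero entry.
\end{lemma}

\begin{proof}
A geodesic of $\lambda$ is equal to or disjoint from each of its reflections. So it meets each mirror orthogonally or runs along it. Hence the geodesics of $\lambda$ project to segments $P_{ij}$, any two of which are equal or disjoint. Since $j\geq i+2$, some entry of $\Theta(\lambda)$ is positive. Disjointness excludes the pattern $i<i'<j<j'$. Choose a segment for which $j-i$ is largest. Then neither $i$ nor $j$ lies strictly between the indices of another segment. One of them belongs to $\{1,\dots,n\}$, because $J_0$ and $J_{n+1}$ are adjacent. The corresponding entry is zero.
\end{proof}

\begin{lemma}\label{lem:initial}
Let $t\in\partial X$. Then $f_t$ is pinched, and the following hold.
\begin{enumerate}
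\item If $\lambda(f_t)=\emptyset$, then either $\sigma(t)=\{1,\dots,n\}$ and $c(f_t)=p_+$, or $\sigma(t)$ meets $\{0,n+1\}$ and $c(f_t)=p_-$.
\item If $\sigma(t)\subset\{1,\dots,n\}$, $\gamma\in\lambda(f_t)$ and $\Theta_k(\gamma)=1$, then $k\in\sigma(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:boundary}, $F(f_t)$ is the subsurface of $\hS$ lying over a regular neighborhood of $\bigcup_{i\in\sigma(t)}J_i$. So $\lambda(f_t)$ consists of the geodesics homotopic to its essential boundary curves. Each maximal cyclic run of indices in $\sigma(t)$ contributes one arc in $\Pi$, which joins the two sides $J_i$, $J_j$ flanking the run. If these sides are not adjacent, the curves over the arc are homotopic to the geodesics over $P_{ij}$, and $f_t$ is pinched.

If they are adjacent, then $\sigma(t)$ is the complement of $\{0,n+1\}$ or of $\{\ell,\ell+1\}$. The arc cuts off a corner, so $F(f_t)$ is the complement of finitely many disjoint disks, and $f_t$ is again pinched. In these two cases $K_{\sigma(t)}$ is a single core, which contains $p_+$ or $p_-$ respectively, and $f_t$ maps it to that point. Both assertions follow.
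\end{proof}

\subsection{Cohomology and a Borsuk--Ulam argument}

\begin{proof}[Proof of Theorem \ref{thm:topology}]
Suppose that every admissible family deforms to a family of pinched maps.

There is a finite set $\mc B$ of simple closed geodesics such that a weighted multicurve $\lambda$ is determined by its geometric intersection numbers $\iota(\lambda)=(i(\lambda,\gamma))_{\gamma\in\mc B}$; see \cite[Expos\'e 6]{FLP}. Enlarge $\mc B$ so that it is $G$-invariant. Then $G$ acts orthogonally on $\mb R^{\mc B}\oplus\mb R^3$. Let $W$ be the orthogonal complement of the fixed subspace, and put $r=\dim W$. Let $E=S^r\times S^r$, on which the two generators of $G$ act by the antipodal maps of the two factors. This action is free.

\begin{claim}\label{claim:twist}
There is a deformation $(d_{e,t,s})$ over $E\times X$ such that every $d_{e,t,1}\circ f_t$ is pinched and
\[
d_{\varrho e,t,s}=\varrho\circ d_{e,t,s}\circ\varrho^{-1}\quad\text{for all }\varrho\in G.
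\]
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:twist}]
Cover $E$ by the translates of compact sets $E_1,\dots,E_q$, where each $E_i$ has a compact neighborhood $E_i'$ whose four translates are disjoint. Start with the family $f_{e,t}=f_t$, which satisfies $f_{\varrho e,t}=\varrho f_{e,t}\varrho^{-1}$. At the $i$-th step, our assumption gives a deformation that pinches the current family over $E_i'\times X$. Multiply its time parameter by a cutoff function of $e$ which equals $1$ on $E_i$ and is supported in the interior of $E_i'$. Transport it to the translates of $E_i'$ by conjugation, and extend it by the identity.

The new family is admissible and has the same equivariance. Since $\Sigma$ is $G$-invariant, it is pinched over all translates of $E_i$. Maps pinched at earlier steps remain pinched. The composition of the $q$ deformations is the required one.
\end{proof}

Let $X'=(\partial X\times[0,1])\cup(X\times\{1\})$. This is an $n$-ball, and $\partial X'=\partial X\times\{0\}$. Put $\mc Z=E\times X'$ and $\mc Z_0=E\times\partial X'$. For $z=(e,t,s)\in\mc Z$, the map $d_{e,t,s}\circ f_t$ is pinched. Let $\lambda_z$ be its multicurve, with unit weights, and let $c_z$ be its vector from Lemma \ref{lem:multicurve}. Both depend equivariantly on $z$. On $\mc Z_0$ they are those of $f_t$, and so they are $G$-invariant.

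We average these data to make them continuous. Give $\mc Z$ the Euclidean distance. Choose radii $0<r_z<\delta$, constant on $G$-orbits, such that Lemma \ref{lem:multicurve}(2) applies to $z$ and every point of $B(z,2r_z)$. Require also that $B(z,r_z)\cap\mc Z_0=\emptyset$ if $z\notin\mc Z_0$. Fix a finite $G$-invariant set of \emph{centers} $z$ whose balls $B(z,r_z)$ cover $\mc Z$. A center is \emph{active} at $y$ if $y\in B(z,r_z)$. Summing over the centers, define
\[
\lambda(y)=\sum_z\big(r_z-|y-z|\big)_+\lambda_z,\qquad c(y)=\sum_z\big(r_z-|y-z|\big)_+c_z.
\]
If $z$ and $z'$ are active at $y$ and $r_{z'}\leq r_z$, then $z'\in B(z,2r_z)$. Hence $\lambda(y)$ is a weighted multicurve. If $\lambda(y)=0$, the active $c_z$ are unit vectors with nonnegative inner products, so $c(y)\neq0$. Only finitely many geodesics occur in these sums, and their weights are continuous in $y$.

Let $\overline\Theta(y)$ be the class of $\Theta(\lambda(y))$ in $\mb R^n/\mb R(1,\dots,1)\cong\mb R^{n-1}$, and let $c_1(y)$ be the first coordinate of $c(y)$. Define continuous maps
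\[
T=(\overline\Theta,c_1):\mc Z\to\mb R^n,\qquad T^\perp=\mathrm{proj}_W\big(\iota(\lambda),c\big):\mc Z\to W.
\]
The map $T$ is $G$-invariant. The map $T^\perp$ is equivariant and vanishes on $\mc Z_0$.

\emph{These two maps have no common zero.} Indeed, if $T^\perp(y)=0$, then $\lambda(y)$ is $\widehat G$-invariant and $c(y)$ lies on the first coordinate axis. If also $T(y)=0$, then $c(y)=0$, and $\lambda(y)=0$ by Lemma \ref{lem:theta}. We have just excluded this. In particular, $T\neq0$ on $\mc Z_0$.

\begin{claim}\label{claim:degree}
For each $e\in E$, the map $T:\{e\}\times\partial X'\to\mb R^n\setminus\{0\}$ has degree $\pm1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:degree}]
Identify $\{e\}\times\partial X'$ with $\partial X$. Every center $z$ active at $t\in\partial X$ lies in $\mc Z_0$. Write $\sigma_z$ for the allowed set attached to its $X$-coordinate. By \eqref{eq:boundary} and the bound $r_z<\delta$,
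\begin{equation}\label{eq:active}
i\in\sigma_z\quad\Longrightarrow\quad t_i<2\delta.
\end{equation}
Let $U=\{t\in\partial X:t_i\leq3\delta\text{ for }1\leq i\leq n\}$. On $U$ we have $t_0,t_{n+1}\geq1/4>2\delta$. The coordinates $t'=(t_1,\dots,t_n)$ identify $U$ with $\{t'\in[0,3\delta]^n:\min t_i=0\}$. Thus the class of $t'$ modulo constants maps $U$ homeomorphically onto a ball about the origin of $\mb R^{n-1}$. Its boundary $\partial U$ is given by $\max_{1\leq i\leq n}t_i=3\delta$.

Suppose that $T(t)$ lies on the ray $\{0\}\times(0,\infty)$. Since $c_1(t)>0$, Lemma \ref{lem:initial}(1) shows that some active center has $\sigma_z=\{1,\dots,n\}$. By \eqref{eq:active}, $t$ lies in the interior of $U$. On $U$, every active center has $\sigma_z\subset\{1,\dots,n\}$, so $c_1\geq0$. It follows that the degree of $T$ is, up to sign, the degree of $\overline\Theta:\partial U\to\mb R^{n-1}\setminus\{0\}$.

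Let $t\in\partial U$, and choose $i\in\{1,\dots,n\}$ with $t_i=3\delta$. No active $\sigma_z$ contains $i$. By Lemma \ref{lem:initial}, we have $\lambda(t)\neq0$ and $\Theta_i(\lambda(t))=0$. By Lemma \ref{lem:theta}, $\Theta_j(\lambda(t))>0$ for some $j$. Then $t_j<2\delta$, by Lemma \ref{lem:initial}(2) and \eqref{eq:active}. For every $s\in[0,1]$, the $j$-th entry of $(1-s)\Theta(\lambda(t))-st'$ is therefore larger than the $i$-th. So $\overline\Theta|_{\partial U}$ is homotopic in $\mb R^{n-1}\setminus\{0\}$ to the class of $-t'$, which has degree $\pm1$.
\end{proof}

We finish with cohomology with $\mb Z_2$ coefficients. Let $B=E/G=\mb{RP}^r\times\mb{RP}^r$. The map $T$ descends to $B\times X'$, and $T^\perp$ becomes a section of the pullback of the bundle $\xi=E\times_GW$ over $B$. The open sets $U_1=\{T\neq0\}$ and $U_2=\{T^\perp\neq0\}$ cover $B\times X'$, and $U_1$ contains $B\times\partial X'$.

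Let $\alpha\in H^n(B\times X',B\times\partial X')\cong\mb Z_2$ be the pullback under $T$ of the generator of $H^n(\mb R^n,\mb R^n\setminus\{0\})$. By Claim \ref{claim:degree}, $\alpha\neq0$. The class $\alpha$ lifts to $H^n(B\times X',U_1)$, and the top Stiefel--Whitney class $w_r(\xi)$ lifts to $H^r(B\times X',U_2)$. Hence $w_r(\xi)\smile\alpha=0$. By the K\"unneth formula, $w_r(\xi)=0$ in $H^r(B)$.

On the other hand, $W$ is a sum of $r$ nontrivial real characters of $G$. So $w_r(\xi)$ is a product of $r$ nonzero linear forms in
\[
H^*(B)=\mb Z_2[u_1,u_2]/(u_1^{r+1},u_2^{r+1}).
\]
This ring agrees with the polynomial ring in degrees at most $r$, so $w_r(\xi)\neq0$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The disk and the annulus are provided by \cite{GJ,SSWZ} and \cite{MNS,AMW}. Suppose that $2\mk g+b\geq3$. By Proposition \ref{prop:facts}(3), there are generic metrics $g_j$ converging smoothly to $g$. By Theorems \ref{thm:minmax} and \ref{thm:topology}, each $(M,g_j)$ contains a minimal surface of genus $\mk g$ with $b$ boundary components. By Proposition \ref{prop:facts}(2), these surfaces subconverge smoothly to a properly embedded free boundary minimal surface of the same type in $(M,g)$.
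\end{proof}

\end{document}
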